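\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\miss}{\mathrm{miss}}

\title{Weighted $k$-Server Admits an $\OO(2^k)$-Competitive Algorithm\\ on Uniform Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the weighted $k$-server problem, each server pays its own weight per unit of distance. On uniform metrics, the randomized competitive ratio is known to lie between $\Omega(2^k)$ and $20^k$. We prove that it is $\Theta(2^k)$ by giving an $\OO(2^k)$-competitive algorithm, which also works for generalized $k$-server on weighted uniform metrics. More generally, if the distinct weights have multiplicities $k_1,\ldots,k_d$, then the worst-case ratio is $\prod_j(k_j+1)$, up to a factor polynomial in $\max_jk_j$. The algorithm maintains a deterministic \textit{shortlist} of $\exp(\OO(2^k))$ configurations, chosen with the help of recursively defined \textit{prices} of requests, and solves a single metrical task system on it. We also show that the assumption of a uniform metric cannot be dropped: on the real line, the randomized competitive ratio is at least doubly exponential in $k$.
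\end{abstract}

\section{Introduction}

In the $k$-server problem~\cite{MMS}, points of a metric space are requested one after another, and each must be visited by one of $k$ servers before the next is revealed. An online algorithm is judged by its \textit{competitive ratio}, which compares the distance its servers travel with the least distance that suffices in hindsight. Randomized algorithms in this paper face an \textit{oblivious adversary}, which fixes the requests before any coin is tossed. On a \textit{uniform metric}, where all non-zero distances are equal, the problem is paging. There, randomization lowers the ratio from $k$~\cite{ST} to $\Theta(\log k)$~\cite{FKLMSY}.

\subsection*{Weighted $k$-server}

Now let the servers have weights $w_1\leq\cdots\leq w_k$, and let server $i$ pay $w_i$ per unit of distance. The aim is a ratio that does not depend on the weights. On uniform metrics, the deterministic ratio is $\exp(\Theta(2^k))$, by the work of Fiat and Ricklin~\cite{FR}, Bansal, Eli\'a\v{s}, and Koumoutsos~\cite{BEK}, and Bansal et al.~\cite{BEKN}.

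For randomized algorithms, Ayyadevara and Chiplunkar~\cite{AC} proved a lower bound of $\Omega(2^k)$. After progress on a relaxation of the problem~\cite{ACS}, Bijoy, Mondal, and Chiplunkar~\cite{BMC} obtained the first upper bound below doubly exponential, namely $\exp(\OO(k^2))$. Hwang~\cite{Hwang} recently improved it to $20^k$, which leaves the base of the exponent undetermined. We determine the ratio up to a constant factor.

\begin{theorem}\label{thm_main}
Weighted $k$-server on uniform metrics has an $\OO(2^k)$-competitive randomized algorithm. Hence its randomized competitive ratio is $\Theta(2^k)$.
\end{theorem}

So, as in paging, the randomized ratio has the order of the logarithm of the deterministic one.

Bijoy et al.\ also proposed studying other metrics, such as the line. Bienkowski~\cite{Bie} has since shown that a ratio depending only on $k$ is achievable on every metric. We show that no singly exponential bound extends that far.

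\begin{theorem}\label{thm_line}
For suitable weights, every randomized algorithm for weighted $k$-server on the real line has competitive ratio $\exp(\Omega(2^k))$.
\end{theorem}

\subsection*{Generalized $k$-server}

In generalized $k$-server on weighted uniform metrics, server $i$ has its own set of points $M_i$ and pays $w_i$ per move. A request $r$ names a point $r[i]\in M_i$ for every $i$, and some server $i$ must stand at $r[i]$. Weighted $k$-server on a uniform metric is the case where the sets $M_i$ coincide and each request names the same point $k$ times. The upper bounds of~\cite{BMC,Hwang} hold for the generalized problem, and so does ours. It also adapts to repeated weights.

\begin{theorem}\label{thm_gks}
Let $k_1,\ldots,k_d$ be positive integers with sum $k$, and put $Q=\prod_{j=1}^d(k_j+1)$ and $\kappa=\max_jk_j$. Consider weights whose distinct values, in increasing order, have multiplicities $k_1,\ldots,k_d$.
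\begin{enumerate}
\item For all such weights, generalized $k$-server on weighted uniform metrics has an $\OO(\kappa^5Q)$-competitive randomized algorithm.
\item For some such weights, every randomized algorithm for weighted $k$-server on a suitable uniform metric has competitive ratio $\Omega(Q/\kappa^5)$.
\end{enumerate}
The implied constants are absolute.
\end{theorem}

Since $k_j+1\leq2^{k_j}$, we have $\kappa^5Q\leq\kappa^5(\kappa+1)2^{-\kappa}\cdot2^k=\OO(2^k)$. For distinct weights, $\kappa=1$ and $Q=2^k$. Thus Theorem~\ref{thm_gks} implies Theorem~\ref{thm_main}, and shows that the ratio of the generalized problem is $\Theta(2^k)$ too. It also gives a ratio polynomial in $k$ whenever $d$ is constant. The product $Q$ appeared earlier in the deterministic bound $\exp(\OO(dk^3Q))$ of~\cite{BEK}.

\subsection*{Our techniques}

We build on an idea of~\cite{FR,BMC}: run the lighter servers alone for a while, and try the next server only at points that account for a large share of their difficulties. In~\cite{BMC}, choosing among these candidates multiplies the ratio by the logarithm of their number. Hwang~\cite{Hwang} made this logarithm an additive term, but his analysis still loses constant factors at each level of the recursion. To reach $\OO(2^k)$, the losses of all levels together must be bounded, even when consecutive weights are close.

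We therefore keep randomness out of the recursion. The recursion only produces a shortlist of configurations for each request, such that some offline solution inside the shortlists is nearly optimal. Following that solution online is a metrical task system on a hierarchically separated tree, and we apply the algorithm of Bubeck, Cohen, Lee, and Lee~\cite{BCLL} once.

To make the induction work, we also give every request a price. We require the shortlists to remain nearly optimal against solutions that may skip requests by paying for them. From the viewpoint of the light servers, a request served by a heavier server is a skipped one. So a position of a heavier server matters only once the requests naming it have accumulated a large price. Prices play the role that demand vectors and contamination play in~\cite{BMC}.

The second ingredient is a pair of time scales. At level $\ell$, a new search for candidates starts in every short phase, so that we react quickly when the offline solution moves. But each search is kept for a number of phases proportional to $\ell^2$, so that replacing searches costs only a $1/\ell^2$ fraction of the total. The resulting losses $(1-1/\ell^2)^{-1}$ have product less than $2$. Meanwhile, each additional server roughly squares the size of the shortlist, whose logarithm is therefore $\OO(2^k)$.

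\subsection*{Organization of the paper}

Section~\ref{sec_prelims} groups the servers by weight and states the one external result behind the algorithm. Section~\ref{sec_scheme} constructs shortlists and prices, and Section~\ref{sec_opt} compares them with the optimum. Section~\ref{sec_alg} gives the online algorithm, and Section~\ref{sec_lower} proves the lower bounds. Three auxiliary proofs are in Appendix~\ref{app}.

\section{Preliminaries}\label{sec_prelims}

An algorithm is $c$-competitive if $\E[\ALG(\rho)]\leq c\cdot\OPT(\rho)+c'$ for all request sequences $\rho=r_1\cdots r_T$, where $c'$ does not depend on $\rho$. Until Section~\ref{sec_lower} we consider the generalized problem. We assume $w_1>0$, since otherwise server $1$ serves everything for free. An \textit{interval} $[s,t]$ is a set of consecutive times in $\{1,\ldots,T\}$; it is empty if $t=s-1$.

For an integer $m\geq1$, give server $1$ the \textit{exponent} $-1$, and give each server $i\geq2$ the exponent $\lfloor\log_{8m}(w_i/w_1)\rfloor$. The servers with a common exponent form an \textit{$m$-group}. We fix $m$ to be the least positive integer for which every $m$-group has at most $m$ servers; clearly $m\leq k$. Let $G_1=\{1\},G_2,\ldots,G_g$ be the $m$-groups in increasing order of exponent. Put $m_\ell=|G_\ell|$ and $\lambda_\ell=w_1(8m)^{e}$, where $e$ is the exponent of $G_\ell$. Then
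\begin{equation}\label{eq_groups}
m_\ell\leq m,\qquad\lambda_\ell\leq w_i\leq8m\lambda_\ell\ \text{ for }i\in G_\ell,\qquad\lambda_{\ell-1}\leq\lambda_\ell/(8m).
\end{equation}
Our analysis loses a factor polynomial in $m$. The next lemma, proved in Appendix~\ref{app}, absorbs it. The point is that a large $m$ forces a large group.

\begin{lemma}\label{lem_group}
$m^3\ln(2m)\cdot\prod_{\ell=1}^g(m_\ell+1)=\OO(\kappa^5Q)$.
\end{lemma}

We add to every $M_i$ a dummy point $\bot$ that is never requested. An assignment $x$ of points to some of the servers \textit{satisfies} a request $r$ if $x[i]=r[i]$ for one of these servers $i$.

\begin{definition}
An \textit{$\ell$-configuration} assigns a point of $M_i\cup\{\bot\}$ to each $i\in G_1\cup\cdots\cup G_\ell$. For two $\ell$-configurations, $\delta(x,y)=\lambda_h$ if $h$ is the largest index such that they differ on $G_h$, and $\delta(x,x)=0$. A \textit{trajectory} $y$ on an interval $I=[s,t]$ is a sequence $y_s,\ldots,y_t$ of $\ell$-configurations. We write
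\[\len(y)=\sum_{u=s+1}^t\delta(y_{u-1},y_u),\qquad\miss(y)=\{u\in I\mid y_u\text{ does not satisfy }r_u\},\]
and $y|_J$ for the restriction of $y$ to a subinterval $J$.
\end{definition}

The function $\delta$ is an ultrametric. By~\eqref{eq_groups}, it approximates the cost of moving:
\begin{equation}\label{eq_distort}
\delta(x,y)\leq\sum_{i:\,x[i]\neq y[i]}w_i\leq8m^2\left(1+\tfrac18+\tfrac1{64}+\cdots\right)\delta(x,y)\leq10m^2\delta(x,y).
\end{equation}

In a \textit{metrical task system} on a finite metric space $(U,\delta)$, a player starts at a state $u_0$. At time $t$ it sees a function $f_t:U\to[0,\infty)$, chooses $u_t\in U$, and pays $\delta(u_{t-1},u_t)+f_t(u_t)$. A \textit{hierarchically separated tree} (HST) is a metric on the leaves of a rooted tree. The distance between two leaves is the label of their lowest common ancestor, and labels decrease by a factor of at least, say, $8$ from parent to child.

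\begin{theorem}[Bubeck, Cohen, Lee, and Lee~\cite{BCLL}; see also~\cite{CL}]\label{thm_mts}
On every HST with $N\geq2$ leaves, metrical task systems have an $\OO(\ln N)$-competitive randomized algorithm. The implied constant is absolute.
\end{theorem}

\section{Shortlists and Prices}\label{sec_scheme}

\begin{definition}
An \textit{$\ell$-scheme} is a deterministic online procedure that, on reading $r_t$, outputs a \textit{price} $\pi_t\geq0$ and a \textit{shortlist} $X_t$. The shortlist is a non-empty finite set of $\ell$-configurations that all satisfy $r_t$. The set $X_0$ contains only the all-$\bot$ configuration. Let
\[R_t=\min\Big\{\sum_{u=1}^t\delta(x_{u-1},x_u)\ \Big|\ x_u\in X_u\text{ for }0\leq u\leq t\Big\}.\]
The \textit{growth} of an interval $I=[s,t]$ is $R(I)=R_t-R_{s-1}$. For a set $A$ of times, $\pi(A)=\sum_{t\in A}\pi_t$.
\end{definition}

Growth is additive over adjacent intervals. Any two $\ell$-configurations are within distance $\lambda_\ell$, so
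\begin{equation}\label{eq_step}
0\leq R_t-R_{t-1}\leq\lambda_\ell.
\end{equation}
We use the constants
\[C_\ell=32m\cdot\frac{\ell}{\ell+1},\qquad D_1=2,\qquad D_\ell=\big(200m^3\ell^4D_{\ell-1}\big)^{m_\ell+1}\quad(\ell\geq2).\]

\begin{definition}\label{def_good}
An $\ell$-scheme is \textit{good} if the following hold on every request sequence.
\begin{itemize}
\item[(S1)] For all $t$ and $h\leq\ell$, any set of members of $X_t$ that agree on $G_{h+1}\cup\cdots\cup G_\ell$ has at most $D_h$ distinct restrictions to $G_h$.
\item[(S2)] For every interval $I$, we have $\pi(I)\leq D_\ell\,(R(I)+\lambda_\ell)$.
\item[(S3)] For every interval $I$ and every trajectory $y$ of $\ell$-configurations on $I$,
\[R(I)\leq C_\ell\,\len(y)+\pi(\miss(y))+16m\lambda_\ell.\]
\end{itemize}
\end{definition}

In words, the shortlists are small, the prices are not too high, and skipping requests at these prices gives little advantage. We construct good schemes by induction on $\ell$.

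\begin{lemma}\label{lem_base}
There is a good $1$-scheme.
\end{lemma}

\begin{proof}
Recall that $G_1=\{1\}$, and let $X_t=\{r_t[1]\}$. Call $t$ a \textit{change} if $t=1$ or $r_t[1]\neq r_{t-1}[1]$. Let $\pi_t=2\lambda_1$ at changes and $\pi_t=0$ otherwise. If $I$ contains $n$ changes, then $R(I)=n\lambda_1$ and $\pi(I)=2n\lambda_1$. So (S1) and (S2) hold.

Consecutive changes request different points. Hence a trajectory $y$ either moves between them or misses one of them. Each change belongs to at most two such pairs, so $(n-1)\lambda_1\leq\len(y)+\pi(\miss(y))$. This gives (S3).
\end{proof}

For the rest of this section and the next, let $2\leq\ell\leq g$ and fix a good $(\ell-1)$-scheme. Put
\[\lambda=\lambda_\ell,\qquad D=D_{\ell-1},\qquad K=8m\ell^2+1,\qquad B=(K+5)D\lambda.\]

A \textit{label} $p$ assigns a point of $M_i\cup\{\bot\}$ to each $i\in G_\ell$. For each label $p$, consider a copy of the $(\ell-1)$-scheme that reads, from time $1$ on, exactly the requests that $p$ does not satisfy. Let $X^p_t$ and $R^p_t$ be its current shortlist and its current value of $R$ after time $t$. Let $\pi^p_t$ be its price for $r_t$, or $0$ if $p$ satisfies $r_t$. Define $R^p(I)$ and $\pi^p(A)$ as before. For each $x\in X^p_t$, the $\ell$-configuration $(x,p)$ satisfies $r_t$. Only finitely many copies will be consulted at any time, and each can be computed from the past requests when needed.

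The $\ell$-scheme decides which copies to consult. Time $t$ belongs to \textit{phase} number $\lfloor R_{t-1}/\lambda\rfloor$, where $R$ refers to the $\ell$-scheme being built. This number is known before $r_t$ arrives. By~\eqref{eq_step}, the phases are consecutive intervals, numbered $0,1,2,\ldots$ without gaps.

The scheme maintains a forest in which every node has a label and a birth time. A node of the current forest with label $p$ and birth time $b$ is \textit{active} at time $t$ if $\pi^p([b,t])\leq B$. Request $r_t$ is processed as follows.
\begin{enumerate}
\item If $t$ is the first time of a phase $a$, create \textit{tree $a$}, consisting of a root with the all-$\bot$ label and birth time $t$, and delete tree $a-K$ if it exists.
\item For every active node, with label $p$ and birth time $b$, and every $i\in G_\ell$ with $p[i]=\bot$, test whether
\[\pi^p\big(\{u\in[b,t]\mid r_u[i]=r_t[i]\}\big)\geq\lambda/m.\]
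If so, let $p'$ be $p$ with its $i$'th entry set to $r_t[i]$. Give the node a child with label $p'$ and birth time $t$, unless it already has a child with that label.
\item Output
\[X_t=\{(x,p)\mid p\text{ labels a node of the forest},\ x\in X^p_t\},\qquad\pi_t=2\sum_{v\text{ active}}\pi_t^{\mathrm{label}(v)}.\]
\end{enumerate}
The label of a new child satisfies $r_t$. So that child has no children at time $t$ and adds nothing to $\pi_t$. Note that inactive nodes still contribute to the shortlist until their tree is deleted.

\begin{lemma}\label{lem_size}
This $\ell$-scheme satisfies (S1) and (S2).
\end{lemma}

\begin{proof}
While a node is active, the prices of its copy sum to at most $B$. It therefore gets at most $mB/\lambda$ children for each $i\in G_\ell$, and at most $m^2(K+5)D$ children altogether. A child's label has one $\bot$ fewer than its parent's, so trees have depth at most $m_\ell$. Since $K+5\leq10m\ell^2$, every tree has at most $S=(11m^3\ell^2D)^{m_\ell}$ nodes. Moreover,
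\begin{equation}\label{eq_D}
2(K+1)(K+5)DS\leq200m^2\ell^4DS\leq D_\ell.
\end{equation}
At most $K$ trees exist at once, so at most $KS\leq D_\ell$ labels occur in $X_t$. This is (S1) for $h=\ell$. For $h<\ell$, members of $X_t$ that agree on $G_\ell$ come from a single set $X^p_t$, so (S1) is inherited.

For (S2), the phase numbers of the first and last times of a non-empty interval $I$ differ by at most $R(I)/\lambda+1$. Hence at most $K+1+R(I)/\lambda$ trees exist during $I$. Each contributes at most $2BS$ to the prices over its whole life. By~\eqref{eq_D},
\[\pi(I)\leq2(K+5)DS\big((K+1)\lambda+R(I)\big)\leq D_\ell(R(I)+\lambda).\qedhere\]
\end{proof}

\section{Comparison with the Optimum Cost}\label{sec_opt}

We now prove (S3). We first record what is known about the copies. The times of an interval $J$ that copy $p$ reads form an interval of its own input. Restricting a trajectory to those times does not increase its length. Since $16m\lambda_{\ell-1}\leq2\lambda$, properties (S2) and (S3) of the copy give
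\begin{align}
\pi^p(J)&\leq D\,(R^p(J)+\lambda_{\ell-1}),\label{eq_ind2}\\
R^p(J)&\leq C_{\ell-1}\len(y')+\pi^p(\miss(y'))+2\lambda\label{eq_ind3}
\end{align}
for every trajectory $y'$ of $(\ell-1)$-configurations on $J$.

\begin{lemma}\label{lem_follow}
If $p$ labels a node of the forest at all times of an interval $J$, then $R(J)\leq R^p(J)+\lambda$.
\end{lemma}

\begin{proof}
Let $J=[s,t]$ be non-empty. Choose $x_u\in X^p_u$ for $0\leq u\leq t$ with total length $R^p_t$, staying put at the times that the copy does not read. The part up to time $s-1$ has length at least $R^p_{s-1}$, so $x_s,\ldots,x_t$ has length at most $R^p(J)$. Now take a sequence attaining $R_{s-1}$, move to $(x_s,p)$ at cost at most $\lambda$, and continue along the configurations $(x_u,p)\in X_u$.
\end{proof}

A \textit{block} is an interval that begins at the first time of a phase and meets at most $K$ phases. It is \textit{full} if it consists of $K$ whole phases and is followed by another phase.

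\begin{observation}\label{obs_growth}
An interval inside one phase has growth less than $2\lambda$. A block has growth less than $(K+1)\lambda$. A full block has growth more than $(K-1)\lambda$.
\end{observation}

Indeed, if $[s,t]$ lies within phases $a,\ldots,a+n-1$, then $R_{s-1}\geq a\lambda$ and $R_t\leq R_{t-1}+\lambda<(a+n+1)\lambda$. For a full block that begins with phase $a$, we have $R_{s-1}<(a+1)\lambda$ and $R_t\geq(a+K)\lambda$.

Call a trajectory of $\ell$-configurations \textit{steady} if its restriction to $G_\ell$ is constant. For a steady trajectory $y$ and a subinterval $J$ of its domain, put
\[\Gamma(J)=C_{\ell-1}\len(y|_J)+\tfrac12\,\pi(\miss(y|_J)).\]
The sum of $\Gamma$ over disjoint subintervals of $I$ is at most $\Gamma(I)$. The next lemma is the main step of the analysis.

\begin{lemma}\label{lem_block}
If $y$ is a steady trajectory on a block $I$, then $R(I)\leq\Gamma(I)+8m\lambda$.
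\end{lemma}

\begin{proof}
Let $I=[s,t]$ and write $y_u=(y'_u,q)$, where $q$ is the constant assignment to $G_\ell$. The tree created at time $s$ exists throughout $I$. Call one of its nodes \textit{consistent} if its label agrees with $q$ in all entries where the label is not $\bot$.

Let $v_0$ be the root, which is consistent. As long as $v_h$ has a consistent child born by time $t$, let $v_{h+1}$ be such a child with the earliest birth time. This gives a path $v_0,\ldots,v_f$ with $f\leq m$ and birth times $s=b_0\leq\cdots\leq b_f$. Put $b_{f+1}=t+1$. The intervals $I_h=[b_h,b_{h+1}-1]$, some possibly empty, partition $I$.

Let $p$ be the label of $v_h$, and let $J$ be a prefix of $I_h$ throughout which $v_h$ is active. We claim that
\begin{equation}\label{eq_prefix}
R^p(J)\leq\Gamma(J)+3\lambda.
\end{equation}
By~\eqref{eq_ind3}, it suffices to show $\pi^p(\miss(y'|_J))\leq\frac12\pi(\miss(y|_J))+\lambda$. Consider a time $u\in\miss(y'|_J)$ with $\pi^p_u>0$, so that $p$ does not satisfy $r_u$.
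\begin{itemize}
\item If $u\in\miss(y)$, then $\pi^p_u\leq\pi_u/2$, because $v_h$ is active.
\item Otherwise $q[i]=r_u[i]$ for some $i\in G_\ell$, and consistency forces $p[i]=\bot$. For each such $i$, the set $\{u'\in J\mid r_{u'}[i]=q[i]\}$ has $\pi^p$-price less than $\lambda/m$. If it did not, then step 2 would give $v_h$ a consistent child by the last time of this set. That time is earlier than $b_{h+1}$, contrary to the choice of the path. Summing over $i$, the times of this second kind have total $\pi^p$-price at most $\lambda$.
\end{itemize}
This proves~\eqref{eq_prefix}.

Suppose first that every $v_h$ is active throughout $I_h$. Then Lemma~\ref{lem_follow} and~\eqref{eq_prefix} give
\[R(I)=\sum_{h=0}^fR(I_h)\leq\sum_{h=0}^f\big(\Gamma(I_h)+4\lambda\big)\leq\Gamma(I)+8m\lambda.\]

Suppose instead that some $v_h$, with label $p$, first becomes inactive at a time $u\in I_h$. Let $J=[b_h,u-1]$. By~\eqref{eq_ind2}, and by~\eqref{eq_step} for the copy,
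\[(K+5)D\lambda<\pi^p([b_h,u])\leq D\big(R^p(J)+2\lambda_{\ell-1}\big)\leq D\big(R^p(J)+\lambda\big).\]
Thus $R^p(J)>(K+4)\lambda$. Now~\eqref{eq_prefix} and Observation~\ref{obs_growth} give $\Gamma(I)\geq\Gamma(J)>(K+1)\lambda>R(I)$.
\end{proof}

\begin{lemma}\label{lem_S3}
The $\ell$-scheme satisfies (S3).
\end{lemma}

\begin{proof}
First let $y$ be steady on $I$. Split $I$ into a possibly empty initial part inside one phase, followed by blocks of which all but the last are full. By Observation~\ref{obs_growth}, the initial part has growth at most $2\lambda$, and there are at most $1+R(I)/(8m\ell^2\lambda)$ blocks. Summing Lemma~\ref{lem_block} over them,
\[R(I)\leq2\lambda+\Gamma(I)+8m\lambda+R(I)/\ell^2.\]
We have $(1-1/\ell^2)^{-1}=C_\ell/C_{\ell-1}\leq4/3$. Therefore
\[R(I)\leq C_\ell\len(y)+\tfrac23\,\pi(\miss(y))+\tfrac{40}{3}m\lambda,\]
which implies (S3) for $y$.

Now let $y$ be arbitrary, and suppose that its restriction to $G_\ell$ changes $n$ times. Cut $y$ into $n+1$ steady pieces, whose lengths sum to $\len(y)-n\lambda$. Adding up (S3) for the pieces gives
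\[R(I)\leq C_\ell\big(\len(y)-n\lambda\big)+\pi(\miss(y))+16m(n+1)\lambda.\]
The lemma follows because $C_\ell\geq16m$.
\end{proof}

\begin{corollary}\label{cor_opt}
There is a good $g$-scheme. On every sequence $\rho$ of $T$ requests, it satisfies $R_T\leq32m\cdot\OPT(\rho)+16m\lambda_g$.
\end{corollary}

\begin{proof}
Existence follows by induction from Lemmas~\ref{lem_base}, \ref{lem_size}, and~\ref{lem_S3}. Apply (S3) on $[1,T]$ to an optimal solution. It misses no request, and its length is at most $\OPT(\rho)$ by~\eqref{eq_distort}.
\end{proof}

\section{The Online Algorithm and its Analysis}\label{sec_alg}

Let $X_0,X_1,\ldots$ be the shortlists of a good $g$-scheme. They change over time, but they fit into one fixed HST. Let $U=\prod_{h=1}^g\{1,\ldots,2D_h\}$. For distinct $u,u'\in U$, let $\delta(u,u')=\lambda_h$, where $h$ is the last coordinate in which they differ. By~\eqref{eq_groups}, this is an HST.

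\begin{lemma}\label{lem_logsize}
$\ln|U|=\OO\big(\ln(2m)\cdot\prod_{\ell=1}^g(m_\ell+1)\big)$.
\end{lemma}

\begin{proof}
Put $a_\ell=\prod_{h\leq\ell}(m_h+1)$, so that $a_1=2$ and $a_\ell\geq2a_{\ell-1}$. By the definition of $D_\ell$,
\[\frac{\ln D_\ell}{a_\ell}=\frac{\ln D_{\ell-1}}{a_{\ell-1}}+\frac{\ln(200m^3\ell^4)}{a_{\ell-1}}.\]
Hence $(\ln D_\ell)/a_\ell\leq1+\sum_{h\geq2}2^{1-h}\ln(200m^3h^4)=\OO(\ln(2m))$ for all $\ell$. Finally, $\ln|U|\leq2\sum_\ell\ln D_\ell$ and $\sum_\ell a_\ell\leq2a_g$.
\end{proof}

\begin{lemma}\label{lem_embed}
Maps $\varphi_t:X_t\to U$ can be chosen online and deterministically so that $\delta(\varphi_{t-1}(x),\varphi_t(x'))=\delta(x,x')$ for all $x\in X_{t-1}$ and $x'\in X_t$.
\end{lemma}

\begin{proof}
Choose $\varphi_0$ arbitrarily. We extend the isometric embedding $\varphi_{t-1}$ to an isometric embedding of $X_{t-1}\cup X_t$, one configuration at a time, and let $\varphi_t$ be its restriction to $X_t$.

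Let $x$ be the next configuration, let $z$ be a nearest one already mapped, and let $\delta(x,z)=\lambda_h$. Let $Y$ be the set of mapped configurations at distance $\lambda_h$ from $x$. They agree with $x$ on all groups above $G_h$ and differ from it on $G_h$. By (S1) at times $t-1$ and $t$, they have at most $2D_h-1$ distinct restrictions to $G_h$. Their images agree in all coordinates above $h$. Two of these images agree in coordinate $h$ exactly when the configurations agree on $G_h$. So some value of coordinate $h$ is not used by the images of $Y$.

Map $x$ to the image of $z$ with coordinate $h$ changed to that value. This preserves the distances from $x$ to $Y$. Every other mapped configuration is at the same distance, larger than $\lambda_h$, from $x$ and from $z$, and the same holds for the images.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_gks}, part 1]
Run the algorithm of Theorem~\ref{thm_mts} on $U$ from the state $u_0=\varphi_0(x_0)$, where $X_0=\{x_0\}$. Handle request $r_t$ as follows.
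\begin{enumerate}
\item Compute $X_t$ and $\varphi_t$.
\item Issue the task $f_t(u)=2\min_{x\in X_t}\delta(u,\varphi_t(x))$, and let $u_t$ be the state chosen in response.
\item Choose $x_t\in X_t$ with $\varphi_t(x_t)$ nearest to $u_t$. Place each server $i$ with $x_t[i]\neq\bot$ at $x_t[i]$, and leave the other servers where they are.
\end{enumerate}
The request is served because $x_t$ satisfies it. Server $i$ moves only if $x_t[i]\neq x_{t-1}[i]$, so by~\eqref{eq_distort} the step costs at most $10m^2\delta(x_{t-1},x_t)$. With $f_0(u_0)=0$, Lemma~\ref{lem_embed} and the triangle inequality give
\[\delta(x_{t-1},x_t)\leq\tfrac12f_{t-1}(u_{t-1})+\delta(u_{t-1},u_t)+\tfrac12f_t(u_t).\]
So our total cost is at most $10m^2$ times the cost paid in the task system.

The tasks are determined by $\rho$ alone, so Theorem~\ref{thm_mts} applies. Their offline optimum is at most $R_T$, because the image of a sequence attaining $R_T$ has length $R_T$ and pays nothing for the tasks. By Corollary~\ref{cor_opt},
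\[\E[\ALG(\rho)]\leq10m^2\cdot\OO(\ln|U|)\cdot32m\cdot\OPT(\rho)+c',\]
with $c'$ independent of $\rho$. By Lemmas~\ref{lem_logsize} and~\ref{lem_group}, the coefficient of $\OPT(\rho)$ is $\OO(\kappa^5Q)$.
\end{proof}

\section{Lower Bounds}\label{sec_lower}

We return to weighted $k$-server. As in~\cite{BEK,AC}, we use the light servers to force a heavy server into a large prescribed set. We give distributions over arbitrarily long inputs on which all deterministic algorithms do badly; this suffices by Yao's principle.

\begin{definition}
An \textit{$(n,c)$-system} on a set $P$ is a family of $n$-element subsets of $P$ with two properties. First, no set of at most $c$ points meets all members. Second, every $p\in P$ lies in a set of at most $c+1$ points that meets all members.
\end{definition}

\begin{lemma}\label{lem_sets}
Given $k_1,\ldots,k_e\in\{1,\ldots,\kappa\}$ with $e\geq0$, there are integers $n_0=1,n_1,\ldots,n_e$ such that an $(n_{j-1},k_j)$-system on $n_j$ points exists for each $j\geq1$, and
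\[\ln(n_e+1)\geq\frac{1}{54\kappa^3}\prod_{j=1}^e(k_j+1).\]
\end{lemma}

The proof is in Appendix~\ref{app}. For an integer $\beta\geq2$, take $k_j$ \textit{light} servers of weight $\beta^j$ for each $j\in\{1,\ldots,e\}$, and some \textit{heavy} servers of weight $\beta^{e+1}$.

\begin{lemma}\label{lem_force}
Suppose all non-zero distances lie in $[1,\Delta]$. There is a number $\gamma$, independent of $\beta$, such that every set $P$ of $n_e$ points has a request sequence $\tau(P)$ with the following properties.
\begin{enumerate}
\item A solution that has no heavy server in $P$ at any request of $\tau(P)$ pays at least $\Delta\beta^{e+1}$ on $\tau(P)$.
\item If a heavy server stays in $P$, then $\tau(P)$ can be served at cost at most $\gamma\beta^e$ by moving only light servers, wherever they start.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma_0(\{p\})$ be a single request to $p$. For $|P|=n_j$, fix on $P$ a copy $\mathcal{F}_j$ of the system from Lemma~\ref{lem_sets}. Let $\sigma_j(P)$ consist, for each $F\in\mathcal{F}_j$ in turn, of $\beta$ repetitions of $\sigma_{j-1}(F)$. We prove two statements by induction on $j$.

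First, a solution that keeps all servers of weight above $\beta^j$ outside $P$ pays at least $\beta^j$ on $\sigma_j(P)$. For $j=0$ no such solution exists. For $j\geq1$, the statement is clear if a server of weight $\beta^j$ moves. Otherwise these $k_j$ servers avoid some $F\in\mathcal{F}_j$, and each of the $\beta$ repetitions of $\sigma_{j-1}(F)$ costs at least $\beta^{j-1}$.

Second, if a server of weight above $\beta^j$ stays at some $p\in P$, then $L$ repetitions of $\sigma_j(P)$ can be served at cost at most $\gamma_j(\beta^j+L\beta^{j-1})$ by moving only servers of weight at most $\beta^j$. Here $\gamma_0=0$ and $\gamma_j=k_j\Delta+2|\mathcal{F}_j|\gamma_{j-1}$. The case $j=0$ is trivial. For $j\geq1$, pay at most $k_j\Delta\beta^j$ to place the servers of weight $\beta^j$ so that, together with $p$, they meet every $F\in\mathcal{F}_j$. Each of the $L|\mathcal{F}_j|$ runs of $\beta$ repetitions then costs at most $2\gamma_{j-1}\beta^{j-1}$.

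Let $\tau(P)$ be $\lceil\Delta\rceil\beta$ repetitions of $\sigma_e(P)$, and let $\gamma=(1+\lceil\Delta\rceil)\gamma_e$.
\end{proof}

The next proof adapts the coupon collector argument of~\cite{AC} to several heavy servers.

\begin{proof}[Proof of Theorem~\ref{thm_gks}, part 2]
Take $e=d-1$, $n=n_e$, and $c=k_d$ heavy servers, on the uniform metric with $n+c$ points. Let $N=\binom{n+c}{c}\geq n+1$. In each round, draw a uniformly random set $Z$ of $c$ points and issue $\tau(P)$ for its complement $P$. With probability at least $1/N$, all heavy servers of the algorithm start the round in $Z$. The algorithm then pays at least $\beta^d$, either by moving one of them or by Lemma~\ref{lem_force}. So it pays at least $\beta^d/N$ per round in expectation.

Offline, cut the rounds greedily into maximal runs in which some $c$-element set is never drawn. Keep the heavy servers on that set during the run, so that one of them is in $P$ in every round. The run lengths are independent and identically distributed. By the coupon collector formula, their mean is $N\sum_{i=1}^N1/i-1\geq N\ln N$. By the elementary renewal theorem, the expected offline cost per round is in the limit at most $c\beta^d/(N\ln N)+\gamma\beta^{d-1}$. For large $\beta$, the first term is the larger one. The ratio is then at least
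\[\frac{\ln N}{2c}\geq\frac{1}{2\kappa}\cdot\frac{Q}{54\kappa^3(\kappa+1)}\geq\frac{Q}{216\kappa^5}.\qedhere\]
\end{proof}

For the line we use \textit{set chasing}: a single point starts at $0$, must move into each requested set, and pays the distance traveled. For sets of size $n$ in general metrics, the randomized ratio is known to be $\Omega(n)$~\cite{FFKRRV}, and even $\Omega(n^2)$~\cite{BCR}. We need the following version for the line, which is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem_chase}
Let $n\geq1$ and $c_n=1+(n-1)/132$. There are $\alpha>0$ and a finitely supported distribution on finite sequences of non-empty subsets of $[0,1]$ with the following properties. Every set has at most $n$ points, and the last set is $\{0\}$. Every deterministic online chaser has expected cost at least $\alpha$, while the expected optimum is at most $\alpha/c_n$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm_line}]
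Take $e=k-1$, all $k_j=1$, and one heavy server. By Lemma~\ref{lem_sets}, $n=n_e$ satisfies $\ln(n+1)\geq2^k/108$. Take the distribution of Lemma~\ref{lem_chase}, and let $L$ bound the number of sets in a sequence. Pad each set $P$ that can occur to a set $P^+\supseteq P$ of exactly $n$ real numbers, each within $\alpha/(4L)$ of $P$. Let $V$ be the finite union of the padded sets. Rescale the line, and $\alpha$ with it, so that the non-zero distances in $V$ lie in some range $[1,\Delta]$.

All servers start at $0$. The input consists of $T$ independent samples, with each set $P$ replaced by $\tau(P^+)$. We may assume that the online algorithm moves a server only to serve a request, since postponing moves never increases the cost. Its servers then stay in $V$.

The algorithm yields an online chaser. Given $P$, feed $\tau(P^+)$ to the algorithm. If its heavy server is in $P^+$ at one of these requests, let $z$ be such a position. Otherwise call this occurrence of $P$ \textit{bad}, and choose any $z\in P^+$. The chaser moves to a point of $P$ nearest to $z$.

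Consider the path from $0$ through the points $z$. Its steps that involve no bad occurrence have total length at most the distance traveled by the heavy server. A bad occurrence is involved in at most two steps, each of length at most $\Delta$, and it costs the algorithm at least $\Delta\beta^k$. So the path has length at most $3\,\ALG/\beta^k$. The chaser travels at most $\alpha/(2L)$ more per set, and it starts each sample at $0$. Hence $T\alpha\leq3\,\E[\ALG]/\beta^k+T\alpha/2$, that is, $\E[\ALG]\geq T\alpha\beta^k/6$.

Offline, let the heavy server chase the sets optimally. By Lemma~\ref{lem_force},
\[\E[\OPT]\leq T\big(\alpha\beta^k/c_n+L\gamma\beta^{k-1}\big)\leq2T\alpha\beta^k/c_n\]
for large $\beta$. The competitive ratio is therefore at least $c_n/12=\exp(\Omega(2^k))$.
\end{proof}

\section{Concluding Remarks and Open Problems}

On uniform metrics, the randomized competitive ratios of weighted $k$-server and of generalized $k$-server with weights are both $\Theta(2^k)$. We have not determined the leading constants, and we do not know whether they agree for the two problems. The powers of $\kappa$ in Theorem~\ref{thm_gks} have not been optimized.

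Our algorithm stores the past requests and doubly exponentially many configurations. So the question of~\cite{BMC} on how much memory a good ratio requires is still open. Beyond uniform metrics, Theorem~\ref{thm_line} and the result of~\cite{Bie} leave open whether a doubly exponential ratio is achievable on every metric.

\appendix
\section{Missing Proofs}\label{app}

\subsection{Missing proof from Section~\ref{sec_prelims}}

\begin{proof}[Proof of Lemma~\ref{lem_group}]
Partition the servers $2,\ldots,k$ into classes of equal weight. Each $G_\ell$ with $\ell\geq2$ is a union of classes. Let $z_\ell$ be the product of $|A|+1$ over the classes $A\subseteq G_\ell$. Then $m_\ell+1\leq z_\ell$ and $\prod_{\ell\geq2}z_\ell\leq Q$. Hence $\prod_\ell(m_\ell+1)\leq2Q$, which settles the case $m=1$.

Let $m\geq2$. By minimality of $m$, some $(m-1)$-group has at least $m$ servers, and this group is not $\{1\}$. Its weights are within a factor less than $8m$ of each other, so its servers lie in at most two $m$-groups. Thus $m_h\geq m/2$ for some $h\geq2$. The group $G_h$ contains at least $m/(2\kappa)$ classes, so $z_h\geq2^{m/(2\kappa)}$. On the other hand, $m_h+1\leq2m$. Therefore
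\[m^3\ln(2m)\prod_\ell(m_\ell+1)\leq m^4\cdot2Q\cdot\frac{2m}{2^{m/(2\kappa)}}=4\kappa^5Q\cdot\frac{(m/\kappa)^5}{2^{m/(2\kappa)}}=\OO(\kappa^5Q).\qedhere\]
\end{proof}

\subsection{Missing proofs from Section~\ref{sec_lower}}

The second construction in the next proof is known from the theory of $\tau$-critical hypergraphs (see~\cite{Tuza}). For $c=1$ it is the set system of~\cite{BEK}.

\begin{proof}[Proof of Lemma~\ref{lem_sets}]
Any $c+1$ disjoint sets of size $n$ form an $(n,c)$-system on $(c+1)n$ points.

For $n\geq2$ there is a second construction. Let $a=\lceil n/2\rceil$, and take a set $A$ of $a+c$ points. For each $c$-element set $Z\subseteq A$, add a set $P_Z$ of $\lfloor n/2\rfloor$ new points, and let $(A\setminus Z)\cup P_Z$ be a member.

Consider a set of at most $c$ points, of which $c-s$ lie in $A$. Those $c-s$ points are contained in $\binom{a+s}{s}\geq s+1$ sets $Z$, while the remaining points meet at most $s$ sets $P_Z$. So some member is missed. On the other hand, any $c+1$ points of $A$ meet all members, and so does $Z\cup\{p\}$ for $p\in P_Z$. We have an $(n,c)$-system on at least $\lfloor n/2\rfloor\binom{a+c}{c}\geq(n/(3c))^{c+1}$ points.

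Use the larger available construction at each step, and put $Q_j=\prod_{h\leq j}(k_h+1)$. Then $n_j\geq Q_j$ and $n_j\geq(n_{j-1}/(3\kappa))^{k_j+1}$. As $k_j+1\geq2$, the second inequality gives
\[\ln\frac{n_j}{9\kappa^2}\geq(k_j+1)\ln\frac{n_{j-1}}{9\kappa^2}.\]
If $Q_e<27\kappa^2$, the claimed bound follows from $\ln(n_e+1)\geq\ln2>1/2$. Otherwise, let $h$ be the first index with $Q_h\geq27\kappa^2$. Then $Q_h\leq54\kappa^3$ and $\ln(n_h/(9\kappa^2))\geq1$. Iterating the displayed inequality gives $\ln n_e\geq Q_e/Q_h\geq Q_e/(54\kappa^3)$.
\end{proof}

The last proof follows a known method, in which requests are split at random between two distant clusters and the offline solution picks the less requested one (see~\cite{FFKRRV,BKRS,BCR}).

\begin{proof}[Proof of Lemma~\ref{lem_chase}]
For $n=1$, take the sequence $\{1\},\{0\}$ and $\alpha=2$. Suppose we have a distribution for $n$, with parameter $\alpha$ and at most $L$ sets per sequence. Put $c=c_n$ and $z=\lceil32c\rceil\leq33c$. Choose an integer $b$ so large that $\varepsilon=1/(2b\alpha)$ satisfies $\varepsilon(L+1)\leq1/2$.

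A \textit{left piece} is a sample scaled by $\varepsilon$, with the point $1$ added to each set. A \textit{right piece} is the image of a left piece under $x\mapsto1-x$. Every piece ends with the set $\{0,1\}$. In a \textit{round}, a fair coin chooses a side, and $b$ independent pieces of that side are issued. The new sequence consists of $z^2$ independent rounds, followed by $\{0\}$. Its sets have at most $n+1$ points.

An online chaser begins each round at $0$ or $1$, and the coin chooses its side with probability $1/2$. Condition on the past and on this event, and say the side is the left one. Let $\theta$ be the probability that the chaser jumps to $1$ during the round. Modify the chaser so that, instead of its first jump, it finishes the current piece inside $[0,\varepsilon]$ and then stops. Finishing costs at most $\varepsilon L$, and the jump costs at least $1-\varepsilon\geq\varepsilon L+1/2$.

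The modified chaser begins each piece with probability at least $1-\theta$, independently of the contents of that piece. If it begins the piece, it does so at $0$, completes it, and pays at least $\varepsilon\alpha$ in expectation. Hence the original chaser pays at least $(1-\theta)b\varepsilon\alpha+\theta/2=1/2$ in expectation. Over all rounds, its expected cost is at least $\alpha'=z^2/4$.

The offline chaser stays on the side that is chosen less often, and pays at most $2$ to go there and return. Let $S$ be a sum of $z^2$ independent uniform signs. By H\"older's inequality, $\E|S|\geq(\E S^2)^{3/2}/(\E S^4)^{1/2}\geq z/\sqrt3\geq z/2$. So the expected number of rounds on that side is $(z^2-\E|S|)/2\leq z^2/2-z/4$. Each of them has expected cost at most $b\varepsilon\alpha/c=1/(2c)$, and the other rounds are free. Since $z\geq32c$, the expected optimum is at most
\[\frac{z^2-z/2}{4c}+2\leq\frac{z^2-z/4}{4c}=\frac{\alpha'}{c}\Big(1-\frac1{4z}\Big)\leq\frac{\alpha'}{c+c/(4z)}\leq\frac{\alpha'}{c+1/132}=\frac{\alpha'}{c_{n+1}}.\qedhere\]
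\end{proof}

\end{document}
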